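# Bounds and Scaling Relations for the Dimensions of Conformally Grown Diffusion Limited Aggregates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the iterated conformal construction of diffusion limited aggregates (DLA) as it is defined, with no smoothing and no rejection of particles. We prove that almost surely the radius $R_n$ of a large cluster of $n$ particles lies between $cn^{1/2}$ and $n^{2/3+o(1)}$, so that its dimension obeys $3/2\le D\le 2$. With no scaling hypothesis, the moments of the bump size of a single cluster give the generalized dimensions $D_q$ for every $q>0$. Whenever $D_3$ exists, so does $D$, and $D=2D_3$. The harmonic measure is carried by particles of age $R_n^{1+o(1)}$, and the random scaling function of Davidovitch and Procaccia degenerates on partitions with more than this number of pieces. The proofs rest on a bound for the effective size of the particles.

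---

Witten and Sander [1] proposed DLA as a model of growth by the accretion of random walkers. Its dimension in the plane, $D\approx1.71$, is known only from computation. Much of its theory uses the iterated conformal maps of Hastings and Levitov [2,3]. In this language Davidovitch and Procaccia [4] expressed the generalized dimensions $D_q$, $q\ge1$, through a conjectured random scaling function. They then obtained $D=1.69\pm0.03$ from Halsey's relation $D=2D_3$ [5]. Later numerical work gave $1.713\pm0.003$ [6]. The relations that tie the conformal maps to these dimensions have remained heuristic. In this Letter we prove them, for $0<q<1$ as well as $q>1$. We also bound the dimension and correct two of the scaling claims of Ref. [4].

The model is defined by independent uniform angles $\theta_n$ and the recursion
$$\Phi^{(0)}(w)=w,\qquad \Phi^{(n)}=\Phi^{(n-1)}\circ\phi_{\lambda_n,\theta_n},\qquad \lambda_n=\frac{\lambda_0}{|{\Phi^{(n-1)}}'(e^{i\theta_n})|^{2}}.\tag{1}$$
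Here $\phi_{\lambda,\theta}(w)=e^{i\theta}\phi_{\lambda,0}(e^{-i\theta}w)$ and $\phi_{\lambda,0}=w^{1-a}\psi^a$, where $\psi(w)$ is the slit map given by $(\psi+1)^2/\psi=(1+\lambda)(w+1)^2/w$, $|\psi|>1$. We allow any $\lambda_0>0$ and $0<a<1$. Ref. [4] takes $a=2/3$.

The cluster $K_n$ is the complement of $\Phi^{(n)}(\{|w|>1\})$. The $n$th particle is $P_n=K_n\setminus K_{n-1}$, and its tip is $\Phi^{(n)}(e^{i\theta_n})$. The first Laurent coefficient $R_n=\prod_{k\le n}(1+\lambda_k)^a$ measures the radius, since $R_n\le\max_{K_n}|z|\le\operatorname{diam}K_n\le4R_n$. Let $\omega_n$ be the harmonic measure of $K_n$, and let $Q$ run over a grid of unit squares. Put
$$Z_q(n)=\sum_Q\omega_n(Q)^q,\qquad D_q(n)=\frac{\log Z_q(n)}{(1-q)\log R_n},\qquad D(n)=\frac{\log n}{\log R_n}.$$
The dimensions $D_q$ and $D$ are the limits of these quantities, when they exist. An overline denotes the average over the next angle, with the history fixed.

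The law $\overline{\lambda_n^{\,p}}\sim n^{-2pD_{2p+1}/D}$ was derived in Ref. [3] by treating all particles as equal in size. Its amplitude at $p=1$ was recently studied by Halsey [7]. For lattice DLA, where particles are indeed equal, Kesten [8] proved that the radius is $O(n^{2/3})$. This is still the best exponent [9]. Losev and Smirnov [10] rederived it from the capacity increments behind Halsey's relation.

These proofs do not apply to Eq. (1), which fixes the particle size only to first order. When the derivative varies across the bump, oversized particles appear, and simulations sometimes discard them [11]. Mathematical work has therefore changed the rule. Carleson and Makarov [12] proved a Kesten-type bound for a regularized deterministic flow. Other authors evaluate the derivative away from the circle [13,14], or omit it [13,15]. To our knowledge no power-law upper bound on $R_n$ was known for Eq. (1) itself.

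Below, $c$ and $C$ are positive constants that may depend on $a$, $\lambda_0$ and $q$, and $\asymp$ means equality up to such factors. We take $n$ large. "With high probability" means with probability $1-O(n^{-2})$. By the Borel–Cantelli lemma, such a statement holds almost surely for all large $n$.

It is convenient to work in the upper half plane, with the $\pi$-periodic functions
$$F_k(\zeta)=\Phi^{(k)}(e^{-2i\zeta}),\qquad E_k=\frac{2\sqrt{\lambda_0}}{|F_k'|},\qquad \delta_k(\zeta)=\operatorname{dist}(F_k(\zeta),K_k).$$
We drop the index when it is clear, and call the curve $y\mapsto F(x+iy)$ the field line of $x$. Step $k+1$ chooses $x_0$ uniformly modulo $\pi$ and sets $\lambda_{k+1}=E_k(x_0)^2$. With $d=d(x_0)=\arctan E_k(x_0)$, we have $F_{k+1}=F_k\circ g$, where $g(\zeta)=x_0+f(\zeta-x_0)$ and
$$f=(1-a)\zeta+as,\qquad \cos s=\frac{\cos\zeta}{\cos d},\qquad s'=\frac{\sin\zeta}{\sqrt{\sin(\zeta-d)\sin(\zeta+d)}}.\tag{2}$$
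Since $s'=(1-\sin^2d/\sin^2\zeta)^{-1/2}$ has positive real part, $|f'|\asymp1+|s'|$. Also $\operatorname{Im}f\ge\operatorname{Im}\zeta$.

The interval $|x-x_0|<d$ is mapped to the arc of the bump. This arc is a graph of height $a\operatorname{arcsinh}E_k(x_0)$ over
$$I(x_0)=\{x:|x-x_0|\le(1-a)d\}.$$
The rest of the period is mapped onto the complement of $I(x_0)$, with $g'\ge1$. Consequently $F_k$ extends continuously to the real line and is injective there modulo $\pi$. On that line $F_k'$ has no zeros and finitely many algebraic singularities per period.

We shall use four classical facts; see Ref. [16] for the function theory. Write $\mu(\zeta)=\min(1,\operatorname{Im}\zeta)$ and $J=[x-y,x+y]$.

(i) Koebe's theorems give
$$\delta\asymp\mu|F'|,\qquad |F''/F'|\le C/\mu,\qquad \delta(x+iy)\ge4R\sinh^2y,\tag{3}$$
$$\delta(x+iy)\le C\,[\mu(iy)/\mu(iy')]^2\,\delta(x+iy')\qquad(0<y'<y\le y'+C).\tag{4}$$
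In particular, for $y\le C$ we have $E(x+iy)\asymp y/\delta(x+iy)$. At such heights $E$ and $\delta$ change by bounded factors when $x$ moves by $O(y)$ or $y$ changes by a bounded factor.

(ii) Let $y\le C$. For at least nine tenths of the points $x'\in J$, the image of the segment $[x',x'+iy]$ lies within $C\delta(x+iy)$ of $F(x+iy)$. This holds because the nontangential maximal functions of normalized univalent maps are uniformly bounded in $L^{1/4}$.

Apply this at height $2y$, and join two such segments at the top. We obtain a *gate*: a curve that separates the box $J\times(0,y]$ from $i\infty$ and whose image lies within $C\delta(x+iy)$ of $F(x+iy)$.

Next, suppose that each $x$ in a set $X$ has a height $y(x)$ at which $F(x+iy)\in U$ and $\delta\le r$. Then, using Vitali's covering lemma for the second inequality,
$$\min(1,y(x))\le C\omega(U^{Cr}),\qquad |X|\le C\omega(U^{Cr}),\tag{5}$$
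where $U^{Cr}$ is the $Cr$-neighborhood of $U$. (If some $y(x)>1$, then $U^{Cr}\supset K$ by Eq. (3).) We also recall Beurling's estimate: a disc of radius $r$ has harmonic measure at most $C\sqrt{r/R}$.

(iii) Integrate $\log F'$ around the box $J\times(0,y]$ and use Eq. (3). For $y\le C$ the mean of $\log E$ over $J$ is then $\log E(x+iy)+O(1)$. Jensen's inequality gives, for every real $p$,
$$E(x+iy)^p\le \frac{e^{C|p|}}{|J|}\int_JE^p.\tag{6}$$
The same mean value shows the following. If $E\le n$ on the real line and $E(x+iy)\ge n^{-12}$, then
$$E\ge cE(x+iy)\quad\text{on a fraction at least }c/\log n\text{ of }J.\tag{7}$$

(iv) Let $0\le Y_k\le b$ be adapted to the growth. Outside an event of probability $2n^{-5}$, each of $\sum_{k\le n}Y_k$ and $\sum_{k\le n}\overline{Y_k}$ is at most twice the other plus $10b\log n$. This follows from the exponential Markov inequality, since $e^t\le1+2t$ and $e^{-t}\le1-t/2$ on $[0,1]$.

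Our first observation is that structures smaller than a particle are buried quickly. Let $\Gamma(x)$ be the measure of the set of $x_0$ for which $x\in I(x_0)$.

**Lemma 1.** *There is a constant $\delta_0\in(0,1]$ with the following property. If $E\le n$ on the real line, $y\ge n^{-11}$ and $\delta(x+iy)\le\delta_0$, then $\Gamma(x)\ge cy/\log n$.*

*Proof.* By Eq. (3), $y\le\sqrt{\delta_0}$ and $E(x+iy)\ge cy/\delta_0$. By Eq. (7), a fraction $c/\log n$ of the points $x_0\in J$ have $E(x_0)\ge cy/\delta_0$. If $\delta_0$ is small, these points have $(1-a)d(x_0)\ge y$, so their bumps cover $x$. ∎

Fix this $\delta_0$, and define
$$h_k(x)=\sup\{y:\delta_k(x+iy)\le\delta_0\},\qquad v_k(x)=F_k(x+ih_k(x)).$$
Thus $v_k(x)$ is the point where the field line, coming from infinity, first gets within $\delta_0$ of the cluster. The height $h$ is a variant of the regularization of Ref. [12]. It is the bump size appropriate to a particle of fixed physical size. Eq. (3) gives $h_k\le R_k^{-1/2}$. We show that the rule (1) never exceeds this size by much.

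**Theorem 1.** *There is a constant $C_0$ such that, with $\Lambda=\exp(C_0\sqrt{\log n})$, the following hold with high probability for all $k\le n$.*

*(a) $E_k(x)\le\Lambda h_k(x)\le\Lambda R_k^{-1/2}$ for every $x$.*

*(b) The $k$th bump has $d\ge n^{-10}$.*

*(c) Let $z_k=v_{k-1}(x_0)$, where $x_0$ is the point chosen at step $k$. Let $B_k$ be the closed disc of radius $r=C\Lambda^2$ about $z_k$. Every path from $P_k$ to infinity meets $K_{k-1}\cup B_k$.*

A particle may therefore fill a large fjord, but only behind a gate of size $n^{o(1)}$.

The ratio $E/h$ need not be monotone under growth, so we bound it by a quantity that is. Let $W_k$ be the set of $\zeta$ that can be joined to $i\infty$ by a path on which $\delta_k>\delta_0$. Define
$$N_k(x)=\sup_{\zeta\in W_k}\frac{\operatorname{Im}\zeta}{|\zeta-x|^2},\qquad A_k(x)=E_k(x)N_k(x).$$
The vertical ray above $x+ih_k(x)$ lies in $W_k$, so $E_k\le A_kh_k$. We also have
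$$\delta(x+iy)\ge c\quad\text{if }y=|\zeta-x|\le1\text{ for some }\zeta\in W.\tag{8}$$
Indeed, the path from $\zeta$ to $i\infty$ must cross the gate of (ii), on which $\delta\le C\delta(x+iy)$.

**Lemma 2.** *Off the new bump, $A_{k+1}(x)\le A_k(g(x))$. On it, that is for $u=d-|x-x_0|>0$,*
$$A_{k+1}(x)\le C(1+\hat A),\qquad \hat A=E_k(x_0+id)\sup_{\zeta\in W_k}\frac{\operatorname{Im}\zeta}{|\zeta-x_0+id|^2},\tag{9}$$
$$|F_{k+1}'(x)|\le \frac{C\,\delta_k(g(x))}{u},\qquad \left|\frac{F_{k+1}''(x)}{F_{k+1}'(x)}\right|\le \frac Cu.\tag{10}$$

*Proof.* Distances to the cluster only decrease, so $g(W_{k+1})\subset W_k$. Off the bump, Julia's lemma gives
$$\frac{\operatorname{Im}\zeta}{|\zeta-x|^2}\le g'(x)\frac{\operatorname{Im}g(\zeta)}{|g(\zeta)-g(x)|^2}.$$
Since $E_{k+1}(x)=E_k(g(x))/g'(x)$, the first claim follows.

For the others take $x_0=0$ and $0\le x<d$, and put $\ell=\sin d\cos x$. Then $\ell\le\sin(d+x)\le2\ell$ and $u\asymp\sin(d-x)\le\ell$. For $0\le y\le\ell$, Eq. (2) gives
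$$|f'(x+iy)|\asymp1+\frac{x+y}{\sqrt{(u+y)\ell}}\asymp\frac{d}{\sqrt{(u+y)\ell}}.\tag{11}$$
Let $m(y)=\mu(f(x+iy))$, which is nondecreasing. We have $\sinh\operatorname{Im}s(x)\asymp\sqrt{u\ell}/\cos d$ and $\ell\ge\sin d\cos d$. Hence
$$m(0)\ge c\,u|f'(x)|.\tag{12}$$
Differentiating Eq. (2) gives $|f''(x)|\le C|f'(x)|/u$. Together with Eqs. (3) and (12), this proves Eq. (10).

Integrating Eq. (11) and using the Schwarz–Pick inequality $y|f'|\le\operatorname{Im}f$, we find
$$|f(x+iy)-f(x)|\le Cy|f'(x+iy)|\le Cm(y).$$
Two consequences follow. First, Eqs. (3) and (4) give
$$|F_k'(f(x+iy))|\le C\,\frac{m(y)}{m(0)}\,|F_k'(f(x))|.$$
Second, since $y|f'(x+iy)|^2\le Cu|f'(x)|^2$, Eq. (12) gives
$$m(y)|f'(x+iy)|\le m(0)|f'(x+iy)|+Cy|f'(x+iy)|^2\le Cm(0)|f'(x)|.$$
Multiplying the two bounds, we obtain
$$E_{k+1}(x)\le CE_{k+1}(x+iy)\le\frac{Cy}{\delta_{k+1}(x+iy)}\qquad(0<y\le\ell).\tag{13}$$

Now let $\zeta\in W_{k+1}$. We must bound $E_{k+1}(x)\operatorname{Im}\zeta/|\zeta-x|^2$, and there are three cases.

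If $|\zeta-x|\le\ell$, Eqs. (8) and (13) with $y=|\zeta-x|$ bound it by $C$.

If $|\zeta-x|>\ell$ and $d>1$, then $|f'(x+i\ell)|\asymp1/\ell$ and $m(\ell)\ge c$. By Eq. (3), $|F_k'|\ge c$ at such heights. Hence $E_{k+1}(x)\le C\ell$, and the bound is again $C$.

If $|\zeta-x|>\ell$ and $d\le1$, then $\ell\asymp d$, and $|f(\zeta)-\zeta|\le Cd$ everywhere by the maximum principle. Eq. (13) at $y=\ell$ gives $E_{k+1}(x)\le CE_k(id)$. Moreover $|f(\zeta)+id|\le C|\zeta-x|$, $\operatorname{Im}f(\zeta)\ge\operatorname{Im}\zeta$ and $f(\zeta)\in W_k$. The bound is therefore $C\hat A$. ∎

The quantity $\hat A$ obeys two estimates:
$$\hat A\le\frac{C}{\delta_k(x_0+id)},\qquad d\,\hat A^p\le C^pV(x_0),\quad\text{where } V(x_0)=\int_{I(x_0)}A_k^p,\quad p\ge1.\tag{14}$$
The first holds because the supremum in Eq. (9) is at most $1/(4d)$. The second follows from Eq. (6), because that supremum is also at most $CN_k(x)$ for every $x\in I(x_0)$. Thus only physically tiny particles can create large values of $A$. We now show that the places where they land are buried faster than they are sharpened.

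*Proof of Theorem 1.* Put $p=\sqrt{\log n}$ and $L=e^{C_1p}$, with $C_1$ chosen below, and let $C_0=3C_1+15$. Call a time $k\le n$ *good* if $\sup A_j\le\Lambda$ for all $j\le k$ and all bumps so far have $d\ge n^{-10}$. Time $0$ is good. At a good time (a) holds. In particular $E_k\le n$ and $R_{k+1}\le R_k+\Lambda^2$, so $R_{k+1}\le n^2$.

We first exclude very small bumps. Since $g'\ge1$, the part of $\int_0^\pi|F_{k+1}'|^{1/2}$ off the bump is at most $\int_0^\pi|F_k'|^{1/2}$. By Eq. (10) the bump adds at most $CR_{k+1}^{1/2}$. At good times the integral is therefore at most $Cn^2$. By Markov's inequality, the next bump has $d<n^{-10}$ with probability at most $Cn^{-3}$.

At a good time let
$$T=\{x_0:\ d\ge n^{-10},\ \delta_k(x_0+id)\le L^{-3}\},$$
and let $\Gamma_T(x)$ be the measure of the set of $x_0\in T$ with $x\in I(x_0)$. If that set is not empty, let $y$ be the supremum of $d(x_0)$ over it. Then $\Gamma_T(x)\le2y$ and $\delta_k(x+iy)\le CL^{-3}$. Eq. (3) gives $Ly\le1$, and Eq. (4) gives $\delta_k(x+iLy)\le C/L\le\delta_0$. Lemma 1 at height $Ly$ yields
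$$\Gamma_T(x)\le\frac{C\log n}{L}\,\Gamma(x).\tag{15}$$

Let $S_k=\int_0^\pi A_k^p$. If $d\ge n^{-10}$, Lemma 2 and Eq. (14) give
$$S_{k+1}\le S_k-V(x_0)+C^pV(x_0)\mathbf 1_T(x_0)+(CL^3)^p.$$
The right side is nonnegative for every $x_0$. By Fubini's theorem, $\int V=\int A_k^p\,\Gamma$ and $\int_TV=\int A_k^p\,\Gamma_T$. For $C_1$ large, Eq. (15) shows that the second term outweighs the third on average. Hence
$$\overline{S_{k+1}\mathbf 1_{\{d\ge n^{-10}\}}}\le S_k+(CL^3)^p.$$
Since $S_0\le C^p$, the expectation of $S_k\mathbf 1_{\{k\text{ good}\}}$ is at most $(n+1)(CL^3)^p$.

So, with high probability, at every good time $k<n$ we have $S_k\le n^4(CL^3)^p$ and the next bump has $d\ge n^{-10}$. Eq. (14) then gives $\hat A\le CL^3n^{14/p}=Ce^{-p}\Lambda$. By Lemma 2, time $k+1$ is good too. Induction proves (a) and (b).

For (c), the particle attached at $x_0$ to $K_k$ lies in the image of the box of size $y=\Lambda h_k(x_0)$ above $x_0$. Suppose $y\le1$. Eq. (4) gives $\delta_k(x_0+iy')\le C(y'/h_k)^2$ for $h_k\le y'\le y$. Hence $F_k(x_0+iy)$, and with it the gate of this box, lies within $C\Lambda^2$ of $v_k(x_0)$. If instead $y>1$, then $R_k\le\Lambda^2$ and $R_{k+1}\le2\Lambda^2$, so the disc contains the whole cluster. ∎

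We can now bound the dimension. The upper bound on the radius adapts the path counting of Kesten [8] to the discs $B_k$.

**Theorem 2.** *With high probability,*
$$c\,n^{1/2}\le R_n\le n^{2/3}e^{C\sqrt{\log n}},$$
*and no unit square contains more than $C\log^3n$ of the first $n$ tips. Hence almost surely*
$$\tfrac32\le\liminf D(n)\le\limsup D(n)\le2.$$

The statement about tips means that they occupy $n^{1-o(1)}$ unit squares. Thus $D$ is also their box counting dimension.

*Proof.* Let $U_k$ be the union of $K_0$ and of those discs $B_j$, $j\le k$, that are linked to $K_0$ by a chain of overlapping discs with increasing indices. We claim that $K_k$ is contained in $U_k$ with its holes filled. Inductively, $B_k$ meets $K_{k-1}$, so it either meets $U_{k-1}$ or lies in a hole of $U_{k-1}$. In both cases Theorem 1(c) gives the claim.

Suppose $K_n$ reaches radius $\rho=C_2rn^{2/3}$. Then some chain ends with $m+1$ discs centered in $|z|\ge\rho/2$, where $m=\lfloor\rho/8r\rfloor$. A center $z_k$ can lie there only if $R_{k-1}\ge\rho/10$. In that case Eq. (5) and Beurling's estimate apply: given the past, $z_k$ falls within $2r$ of a specified point with probability at most $C\sqrt{r/\rho}$. Summing over the indices, such a chain exists with probability at most
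$$n\left(\frac{en}{m}\right)^m\left(C\sqrt{r/\rho}\right)^m\le n\left(CC_2^{-3/2}\right)^m.$$
For large $C_2$ this is below $n\exp(-n^{2/3})$, which proves the upper bound.

For the lower bound put $Y_{k+1}=R_k^2\log(1+\lambda_{k+1})$, so that $R_{k+1}^2-R_k^2\ge2aY_{k+1}$. The mean value property gives
$$\overline{\log\lambda_{k+1}}=\log(\lambda_0/R_k^2).\tag{16}$$
By convexity of $t\mapsto\log(1+e^t)$,
$$\overline{Y_{k+1}}\ge R_k^2\log(1+\lambda_0/R_k^2)\ge\log(1+\lambda_0).$$
As long as $k$ is good and $R_k\le n^{0.7}$, we have $Y_{k+1}\le\Lambda^2R_k\le n^{3/4}$. Applying (iv) to the sequence stopped when these conditions fail gives $R_n^2\ge cn$.

Finally, fix a square $Q$ and consider the good times $k$ at which $K_k$ already meets $Q$. Let $X_k$ be the set of $x$ whose field line meets $Q$ at a height at least $n^{-11}$. By Theorem 1(b), every tip in $Q$ except the first comes from a choice $x_0\in X_k$.

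For $x\in X_k$, follow the field line outward from $Q$ for unit length. On this stretch $\delta_k\le3$, so $y\le1$, and $\int\delta_k\,dy/y\ge c$. Thus the stretch contains a point $F_k(x+iy)$ with $c/\log n\le\delta_k\le3$. By Eq. (7), a fraction $c/\log n$ of the points $x_0\in J$ have $E_k(x_0)\ge cy$. The particle attached at such a point contains $F_k(x_0+ic'y)$ for a constant $c'>0$. That point is within $C$ of $Q$ and at distance at least $c/\log n$ from $K_k$.

Call a step *productive* if its particle contains a point with these two properties. By Vitali's lemma, step $k+1$ is productive with probability at least $c|X_k|/\log n$. The points so produced are $c/\log n$ apart, so there are at most $C\log^2n$ productive steps. By (iv), $\sum_k|X_k|\le C\log^3n$. A second use of (iv) bounds the number of steps with $x_0\in X_k$ by $C\log^3n$. We conclude by a union bound over the $O(n^2)$ squares that the cluster can reach. ∎

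We turn to the generalized dimensions.

**Theorem 3.** *Almost surely, for every $q>0$,*
$$\overline{\lambda_{n+1}^{(q-1)/2}}=Z_q(n)\,e^{O(\sqrt{\log n})}.\tag{17}$$
*Moreover, almost surely $a\sum_{k\le n}\overline{\lambda_k}=(1+o(1))\log R_n$, and*
$$\liminf2D_3(n)\le\liminf D(n)\le\limsup D(n)\le\limsup2D_3(n).\tag{18}$$
*In particular, if $D_3$ exists then $D$ exists, $D=2D_3$, and $3/4\le D_3\le1$.*

Eq. (17) is the moment law of Ref. [3], now for an individual cluster and all $p>-1/2$.

*Proof.* We first bound the length of the boundary inside a square. Let $\gamma_k$ be the physical arc of the $k$th bump, without its two ends $u<\eta=\exp(-\log^2n)$. By the second part of Eq. (10), $\gamma_k$ consists of at most $C\log^2n$ arcs along each of which the tangent turns by less than $\pi/4$. Its length in any unit square is therefore at most $C\log^2n$. By the first part,
$$\int_{\gamma_k}\frac{|dz|}{\operatorname{dist}(z,K_{k-1})}\le C\log^2n.$$

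Suppose $\gamma_k$ meets $Q$. If its length is at least $1$, it contains a point within distance $1$ of $Q$ and at distance at least $c/\log^2n$ from $K_{k-1}$. These points are mutually separated, so there are at most $C\log^4n$ such $k$. If its length is less than $1$, its tip is within distance $1$ of $Q$, and Theorem 2 allows at most $C\log^3n$ such $k$. Hence, apart from the omitted ends, $\partial K_n$ has length at most $C\log^6n$ in each square.

The ends are negligible. Because $g'\ge1$, later growth does not increase their contribution to $\int|F'|^{1-q}dx$ for $0<q\le1$. By Eq. (10) the total contribution is at most $Cn^3\eta^q$, which is smaller than any power of $n$. At $q=1$ this bounds their harmonic measure. For comparison, $Z_q\ge1$ for $q<1$, and $Z_q^{1/q}\ge cn^{-2}$ for $q>1$.

Write $\mathcal M_q=\pi^{-1}\int_0^\pi E_n^{q-1}dx$ for the left side of Eq. (17). On the boundary, $d\omega=cE\,|dz|$ and $\mathcal M_q=c\int E^q|dz|$. Hölder's inequality in each square now gives
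$$\mathcal M_q\ge c(\log n)^{-6(q-1)}Z_q\quad(q>1),\qquad \mathcal M_q\le C(\log n)^{6(1-q)}Z_q\quad(q<1).$$

For the opposite bounds let $Q^*$ be the union of the squares within a fixed large distance of $Q$. Then $\sum_Q\omega(Q^*)^q\le CZ_q$.

Let $q>1$. By Eq. (5), the points $x$ with $v_n(x)\in Q$ have total measure at most $C\omega(Q^*)$, and each has $h_n(x)\le C\omega(Q^*)$. Theorem 1(a) therefore gives $\mathcal M_q\le C\Lambda^{q-1}Z_q$.

Let $q<1$, and let $F_n(x)\in Q$. Starting from the boundary, the field line of $x$ attains length $1$ at some height $y\le1$, and Eq. (5) gives $y\le C\omega(Q^*)$. Thus $\sup_{y\le1}|F_n'(x+iy)|\ge c/\omega(Q^*)$. We apply Eq. (6) with $p=(q-1)/2$, and then the Hardy–Littlewood maximal theorem in $L^2$:
$$\mathcal M_q\ge c\int_0^\pi\sup_{y\le1}|F_n'(x+iy)|^{1-q}dx\ge c\sum_Q\omega(Q)\,\omega(Q^*)^{q-1}.$$
By Hölder's inequality, $Z_q$ is at most the $q$th power of the last sum times $(\sum_Q\omega(Q^*)^q)^{1-q}$. Hence $\mathcal M_q\ge cZ_q$, and Eq. (17) is proved.

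By Theorems 1 and 2, $\sup_xE_n\to0$ and $R_n\to\infty$ almost surely. So $\log R_n=(a+o(1))\sum_{k\le n}\lambda_k$. A divergent sum of bounded nonnegative adapted variables is almost surely asymptotic to the sum of their conditional means [17]. Applied to $\min(1,\lambda_k)$, this gives the second assertion.

Put $b_n=\exp(a\sum_{k\le n}\overline{\lambda_k})=R_n^{1+o(1)}$. For $\beta>0$, Eq. (17) gives
$$b_{n+1}^\beta-b_n^\beta=(a\beta+o(1))\,b_n^\beta\,\overline{\lambda_{n+1}}=R_n^{\beta-2D_3(n)+o(1)}.$$
If $\beta<\liminf2D_3(n)$, these increments tend to zero, so eventually $b_n^\beta\le n$. If $\beta>\limsup2D_3(n)$, they tend to infinity, so eventually $b_n^\beta\ge n$. This is Eq. (18). ∎

Lastly we consider the complementary dynamics of Ref. [4], which applies the elementary maps to a point of the unit circle in the order $n,n-1,\dots$. Define the *age* of the point as the number of steps it needs to leave the circle. Age $j$ means that $\Phi^{(n)}$ sends it to $P_{n+1-j}$.

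For the binary scaling function, cut the circle into $M$ equal arcs and halve each one. The ratio $\sigma$ is the chord of the image of a half, divided by the chord of the image of the whole arc.

**Theorem 4.** *Almost surely the following hold for every $\epsilon>0$ as $n\to\infty$.*

*(a) The fraction of the circle with age between $R_n^{1-\epsilon}$ and $R_n^{1+\epsilon}$ tends to $1$.*

*(b) If $M\ge R_n^{1+\epsilon}$, the empirical distribution of the ratios $\sigma$ tends to the point mass at $1/2$.*

*Proof.* Write $R=R_n$ and take $\epsilon$ small. We use the universal integral means bound [16,18]
$$\int_0^\pi[RE(x+iy)]^t\,dx\le Cy^{-Ct^2}\qquad(0<t\le1,\ 0<y\le1).$$
Since $h\le CE(x+ih)$, we have $h\le1/R+C\sup_{y\ge1/R}E(x+iy)$. Theorem 1(a) and the radial maximal theorem for $1/F'$ give
$$\mathcal M_{1+t}\le C\Lambda^tR^{-t+Ct^2}.\tag{19}$$
As $t$ is arbitrarily small, the positive part of $\log(RE_n)$ has mean $o(\log R)$. By Eq. (16), so does the negative part. Hence $E_n\ge R^{-1-\epsilon}$ outside a set of measure $o(1)$.

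By Theorem 1(c), a field line that ends on $P_k$ meets $B_k$. By Eq. (5), the harmonic measure of the last $m$ particles is thus at most $C$ times that of $Cmr^2$ unit squares. Hölder's inequality bounds it by
$$C\,[(mr^2)^tZ_{1+t}]^{1/(1+t)}.$$
For $m\le R^{1-\epsilon}$ and small $t$, this tends to zero by Eqs. (17) and (19). This is the lower bound on the age.

For the upper bound fix $b\in[1/n,1]$ such that $m=\lceil n^\epsilon/b\rceil\le n$. For $j\ge n-m$, let $H_j$ be the measure of the set of $x$ with $F_j(x)\in K_{n-m}$ and $E_j(x)\ge b$. At a good time each such $x$ has $h_j\ge b/\Lambda$, so Lemma 1 gives $\Gamma(x)\ge cb/(\Lambda\log n)$. The map $g$ sends the set at time $j+1$ into the uncovered part of the set at time $j$, and $g'\ge1$. Therefore
$$\overline{H_{j+1}}\le\Big(1-\frac{cb}{\Lambda\log n}\Big)H_j.$$
After $m$ steps Markov's inequality gives $H_n\le1/n$ with high probability, simultaneously for all such dyadic $b$. Choose $b$ between $\frac12R^{-1-\epsilon}$ and $R^{-1-\epsilon}$. Outside a set of measure $o(1)$, the age is then at most $3n^\epsilon R^{1+\epsilon}\le R^{1+4\epsilon}$. This proves (a).

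For (b) take $m=\lfloor R^{1+\epsilon/2}\rfloor$. The exposed corners of the last $m$ particles cut a period into at most $2m$ intervals. By (a), intervals of total length $\pi-o(1)$ are each mapped into the arc of a single one of these particles, say $P_k$.

On such an interval $F_n=F_k\circ G$, with $G$ real. Let $x$ be at distance $\xi$ from its endpoints. By reflection, $G$ is univalent in the disc of radius $\xi$ about $x$. Koebe's theorems give $|G''/G'|\le4/\xi$ and $\xi G'\le4u$, where $u$ is the distance from $G(x)$ to the corners of the $k$th bump. With Eq. (10) we obtain $|F_n''/F_n'|\le C/\xi$.

The points with $\xi<(mM)^{-1/2}$ have measure $O(\sqrt{m/M})=o(1)$. Thus on all but $o(M)$ of the $M$ arcs, $F_n'$ is constant up to a factor $1+O(\sqrt{m/M})$. On those arcs $\sigma=1/2+o(1)$. ∎

Theorem 4 amends Ref. [4] in two respects. First, the mean number of complementary steps was estimated there as $n^{D_2/D}$. The typical number is in fact $n^{1/D+o(1)}$, so that estimate is too small whenever $D_2<1$. Second, a universal distribution of $\sigma$ was conjectured throughout $1\ll M\ll n$. By Theorems 2 and 4, the limit is the point mass at $1/2$ already for $M\ge n^{2/3+\epsilon}$. A nontrivial scaling function can exist only for $M\le n^{1/D+o(1)}$. This accounts for the peak at $\sigma=1/2$ that was seen in Ref. [4] at values of $M$ far below $n$.

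We have not proved that the limit $D$ exists, nor computed its value, and Kesten's exponent for lattice DLA is not improved here. Theorem 3 reduces the existence and the value of $D$ to the decay of the single moment $\overline{\lambda_{n+1}}$ as a power of $R_n$. It remains open whether a universal scaling function exists for $1\ll M\le R_n^{1-\epsilon}$, and whether either inequality in $3/2\le D\le2$ is strict.

---

[1] T. A. Witten and L. M. Sander, Phys. Rev. Lett. **47**, 1400 (1981).

[2] M. B. Hastings and L. S. Levitov, Physica D **116**, 244 (1998).

[3] B. Davidovitch, H. G. E. Hentschel, Z. Olami, I. Procaccia, L. M. Sander and E. Somfai, Phys. Rev. E **59**, 1368 (1999).

[4] B. Davidovitch and I. Procaccia, *Conformal theory of the dimensions of diffusion limited aggregates*, Europhys. Lett. **48**, 547 (1999).

[5] T. C. Halsey, Phys. Rev. Lett. **59**, 2067 (1987).

[6] B. Davidovitch, A. Levermann and I. Procaccia, Phys. Rev. E **62**, R5919 (2000).

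[7] T. C. Halsey, *Exact amplitude relations for diffusion-limited aggregation*, arXiv:2607.02216.

[8] H. Kesten, J. Phys. A **20**, L29 (1987).

[9] A. Dembo and M. Junge, *Diffusion-limited aggregation: boundary, vacancies, and shape exclusion*, arXiv:2610.37625.

[10] I. Losev and S. Smirnov, *How long are the arms in DBM?*, arXiv:2307.14931.

[11] M. G. Stepanov and L. S. Levitov, Phys. Rev. E **63**, 061102 (2001).

[12] L. Carleson and N. Makarov, Commun. Math. Phys. **216**, 583 (2001).

[13] S. Rohde and M. Zinsmeister, Topology Appl. **152**, 26 (2005).

[14] F. Johansson Viklund, A. Sola and A. Turner, arXiv:1309.2194; J. Norris, V. Silvestri and A. Turner, Commun. Math. Phys. **405**, 74 (2024).

[15] J. Norris and A. Turner, Commun. Math. Phys. **316**, 809 (2012); N. Berger, E. B. Procaccia and A. Turner, Ann. Appl. Probab. **32**, 3331 (2022).

[16] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps* (Springer, Berlin, 1992).

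[17] L. E. Dubins and D. A. Freedman, Ann. Math. Statist. **36**, 800 (1965).

[18] N. G. Makarov, Proc. London Math. Soc. **51**, 369 (1985).
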